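\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}
\def\bZ{\mathbb Z}\def\bR{\mathbb R}\def\bC{\mathbb C}
\def\bP{\mathbb P}\def\bE{\mathbb E}\def\bS{\mathbb S}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bc{\mathbf c}\def\bh{\mathbf h}
\def\bm{\mathbf m}\def\bs{\mathbf s}\def\bu{\mathbf u}\def\bv{\mathbf v}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}\def\0{\mathbf 0}
\def\bxi{\boldsymbol\xi}\def\bze{\boldsymbol\zeta}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cP{\mathcal P}\def\cU{\mathcal U}\def\cX{\mathcal X}
\def\fs{\mathfrak s}\def\sM{\mathsf M}\def\dd{\,\mathrm d}

\begin{document}
\title[Random affine hypersurfaces]{The integral Hasse principle for random affine hypersurfaces}
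\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Hasse principle for almost all polynomial equations of degree $d$ in $n>d$ variables with indefinite leading form. If the leading form is prescribed and $d\ge3$, the result extends to the critical case $n=d$, which includes affine cubic surfaces. For these surfaces a small linear perturbation is enough. For instance, $x^3+y^3+z^3+az=k$ is soluble in integers for almost all locally soluble pairs with $|k|\le K$ and $|a|\le K^{2/9+\eps}$. The proofs use variance estimates, obtained mainly by counting coefficient vectors in lattices.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\cP_{n,d}$ be the set of polynomials in $\bZ[x_1,\dots,x_n]$ of degree at most $d$. For $P\in\cP_{n,d}$, write $\|P\|$ for the Euclidean norm of its coefficient vector, and put
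\[r(P;B)=\#\{\bx\in\bZ^n:P(\bx)=0,\ \|\bx\|\le B\}.\]
We call $P$ \emph{admissible} if it has a zero in $\bZ_p^n$ for every prime $p$. Our polynomials will always have an \emph{indefinite} leading form, meaning one that takes both signs on $\bR^n$. This is automatic in odd degree, and it guarantees real zeros. The integral Hasse principle for such a $P$ asserts that if $P$ is admissible, then it has a zero in $\bZ^n$.

For rational points, Poonen and Voloch \cite{PV} conjectured that almost all Fano hypersurfaces satisfy the Hasse principle. This was proved by Browning, Le Boudec and Sawin \cite{BLS}, apart from the case of cubic surfaces, which is due to Browning and Zanoli \cite{BZ}. Our purpose is to answer the corresponding question for integral points. One expects on the order of $B^{n-d}$ zeros with $B<\|\bx\|\le2B$. The analogue of the Fano range is therefore $n>d$, but solutions should persist in the critical, or log Calabi--Yau, case $n=d$.

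We consider four families $\cF(T)$, each obtained from a fixed polynomial by letting some of its coefficients run over a region that grows with $T$. Write $\bP_T$ and $\bE_T$ for proportions and averages over $\cF(T)$. Let $\rho_p$ be the probability of a zero in $\bZ_p^n$ when the varying coefficients are drawn from $\bZ_p$ with Haar measure, and let $\rho=\prod_p\rho_p$. For each family we shall prove that
\begin{equation}\label{HP}
\lim_{T\to\infty}\bP_T(P\text{ is admissible})=\lim_{T\to\infty}\bP_T\bigl(r(P;T\psi(T))\ge M\bigr)=\rho>0
\end{equation}
for every $M\ge1$ and every function $\psi$ tending to infinity.

\begin{thm}\label{main}
The relation \eqref{HP} holds in each of the following cases.
\begin{enumerate}
\item We have $n>d\ge2$, and the family is
\[\cF_1(T)=\{P\in\cP_{n,d}:\|P\|\le T,\text{ the degree $d$ part of $P$ is indefinite}\}.\]
\item We have $n\ge d\ge3$, $F\in\bZ[x_1,\dots,x_n]$ is any indefinite form of degree $d$, and the family is
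\[\cF_2(T)=\{F+G:G\in\cP_{n,d-1},\ \|G\|\le T\}.\]
\end{enumerate}
\end{thm}

In particular, the integral Hasse principle holds for almost all affine cubic surfaces with any given leading form. For such surfaces much less averaging is needed.

\begin{thm}\label{linear}
Let $f\in\bZ[x_1,x_2,x_3]$ be a cubic polynomial whose leading form $F$ defines a plane curve, possibly reducible, that is smooth or has only nodes. Let $1/2<\theta<2$. Then \eqref{HP} holds for
\[\cF_3(T)=\{f(\bx)+\ba\cdot\bx-k:\ (\ba,k)\in\bZ^4,\ \|\ba\|\le T^\theta,\ |k|\le T^3\}.\]
\end{thm}

\begin{thm}\label{cubes}
Let $2/3<\theta<2$. Then \eqref{HP} holds for
\[\cF_4(T)=\{x_1^3+x_2^3+x_3^3+ax_3-k:\ (a,k)\in\bZ^2,\ |a|\le T^\theta,\ |k|\le T^3\}.\]
The inadmissible pairs are those with $a\equiv0$ and $k\equiv\pm4\pmod 9$, so that $\rho=79/81$.
\end{thm}

For an individual polynomial with nonsingular leading form, Birch's method \cite{Bi} applies when $n>(d-1)2^d$, and Browning and Heath-Brown \cite{BH} treat cubics with $n\ge10$. Quadrics have their own theory (see \cite{CX}), and we include $d=2$ only because it needs no extra work. Among results for random equations, Browning, Sofos and Ter\"av\"ainen \cite{BST} proved the integral Hasse principle for almost all equations that set a norm form equal to a polynomial in one variable.

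Far less is known when $n=d$. Heath-Brown \cite{HB} conjectured that every $k\not\equiv\pm4\pmod9$ is a sum of three cubes in infinitely many ways, and Browning and Wilsch \cite{BW} give heuristics for general log K3 cubic surfaces. The integral Hasse principle can fail for these surfaces \cite{GS,LMU}. Ghosh and Sarnak \cite{GS} proved that it holds for almost all Markoff surfaces $x^2+y^2+z^2-xyz=k$, and Mishra \cite{Mi} sharpened their estimate. Ghosh and Sarnak also suggest that, for every non-degenerate ternary cubic polynomial, the number of representations of $k$ may tend to infinity along almost all admissible $k$. Their method needs the leading form to have a rational linear factor. For sums of three cubes, Diaconu \cite{Di} and Wang \cite{Wa} obtained almost all admissible $k$ under unproved hypotheses.

Theorem \ref{linear} establishes the suggestion of Ghosh and Sarnak unconditionally for smooth and nodal leading forms, on average over linear coefficients of size $|k|^{1/6+\eps}$. It says nothing about a fixed polynomial such as $x^3+y^3+z^3$. Nor do we treat $\cF_1$ when $n=d$, where the least solution is expected to be exponentially large in $T$.

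For a positive integer $W$, define the local factor
\[\sigma_W(P)=W^{1-n}\#\{\bx\bmod W:P(\bx)\equiv0\bmod W\}.\]
Write $\bP$ and $\bE$ for probability and expectation when the varying coefficients are drawn from $\prod_p\bZ_p$. Each family equidistributes modulo $W$, so $\bP_T$ tends to $\bP$ on events defined by $\sigma_W$. The results above rest on the next two theorems, which apply to all four families.

\begin{thm}\label{local}
We have $\rho>0$. For every $\eps>0$ there is a $c>0$ such that $\bP(\sigma_W\ge c)\ge\rho-\eps$ for all $W\ge1$.
\end{thm}

\begin{thm}\label{variance}
Let $0<\eta<1$. There exist $C\ge1$ and functions $N_T,J_T:\cF(T)\to\bR_{\ge0}$ such that $N_T(P)\le\eta\,r(P;CT)$ and
\[\limsup_{T\to\infty}\bP_T(J_T<1/2)\ll\eta,\qquad
\limsup_{m\to\infty}\,\limsup_{T\to\infty}\bE_T(N_T-\sigma_{m!}J_T)^2\ll\eta.\]
Here the implied constants depend only on the family.
\end{thm}

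\begin{proof}[Proof of \eqref{HP} assuming Theorems \ref{local} and \ref{variance}]
An admissible $P$ has $\sigma_{m!}(P)>0$ for all $m$, and $\bP(\sigma_{m!}>0)\to\rho$ by compactness. Hence
\[\limsup_{T\to\infty}\bP_T(P\text{ is admissible})\le\rho.\]
Given $\eps>0$, take $c$ from Theorem \ref{local} and let $\eta<c/(4M)$. If $\sigma_{m!}(P)\ge c$, $J_T(P)\ge1/2$ and $r(P;CT)<M$, then $|N_T-\sigma_{m!}J_T|\ge c/4$ at $P$. Chebyshev's inequality now gives
\[\liminf_{T\to\infty}\bP_T\bigl(r(P;T\psi(T))\ge M\bigr)\ge\rho-\eps-O(\eta+\eta/c^2).\]
Let $\eta\to0$ and then $\eps\to0$. Since a polynomial with an integer zero is admissible, \eqref{HP} follows.
\end{proof}

\section*{Outline of the proof}
Section \ref{seclocal} contains the proof of Theorem \ref{local} and the congruence calculation in Theorem \ref{cubes}. The remaining three sections prove Theorem \ref{variance} for $\cF_1$ and $\cF_2$, for $\cF_3$, and for $\cF_4$.

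The comparison of a counting function with a local model in mean square is the strategy of \cite{BLS} and \cite{GS}. When $n=d$, a region of size $T$ contains only boundedly many zeros on average, so the diagonal terms of the variance are as large as the main term. We make them small by spreading a weight along the unbounded part of the real locus, a device taken from \cite{Di,GS,Wa}.

The off-diagonal terms count polynomials that vanish at two given points, and these form a coset of a lattice. In Section \ref{seclattice} we control its successive minima by discarding a few points and multiplying linear forms. This argument is due to Browning and Zanoli \cite{BZ}, who build on \cite{Za}. For $\cF_3$ the lattice depends only on the difference of the two points, and we must also handle the badly shaped lattices. Section \ref{secquadric} does so using a count of integer points near quadrics that remains useful as the quadric degenerates. Section \ref{seccubes} uses the circle method.

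\section*{Notation}
We write $e(t)=e^{2\pi it}$, $\hat\bh=\bh/\|\bh\|$, and $\bS^2$ for the unit sphere in $\bR^3$. For a real number $t$, $\|t\|$ is its distance to the nearest integer. A non-zero $\bh\in\bZ^n$ is always factored as $g\bh_0$, with $g\ge1$ and $\bh_0$ primitive. Euler's function is $\varphi$. If $\Phi$ has no singular zero on the support of $w\in C_c^\infty$, we put
\[\int w\,\delta(\Phi)=\int_{\Phi=0}\frac{w\dd S}{\|\nabla\Phi\|}=\lim_{t\to0^+}\frac1{2t}\int_{|\Phi|\le t}w.\]
In Sections \ref{seclattice}--\ref{seccubes}, $T$ is large, $o(1)$ refers to $T\to\infty$, and implied constants may depend on the weight functions unless we say otherwise.

\section{The Density of Admissible Equations}\label{seclocal}
In every family, the constant term and the coefficient of $x_n$ are among those that vary. In particular $\bE\sigma_W=1$. Put $\fs(W)=\bE\sigma_W^2$.

\begin{lemma}\label{moments}
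We have $\fs(W)=\sum_{q\mid W}\gamma(q)$, where $\gamma(1)=1$ and $0\le\gamma(q)\ll q^{-4/3}$. For $\cF_1$, $\cF_2$ and $\cF_3$ we have $\gamma(q)=\varphi(q)q^{-n}$, and for every $\bx\in\bZ^n$,
\begin{equation}\label{palm}
\bE\bigl(\sigma_W\mid P(\bx)\equiv0\bmod W\bigr)=\fs(W).
\end{equation}
\end{lemma}
\begin{proof}
In the first three families all the linear coefficients vary. So $(P(\bx),P(\by))$ is uniformly distributed on the subgroup of $(\bZ/W\bZ)^2$ where the two entries agree modulo $\gcd(\by-\bx,W)$. Both entries vanish with probability $\gcd(\by-\bx,W)/W^2$. The left side of \eqref{palm} is therefore
\[W^{-n}\sum_{\bh\bmod W}\gcd(\bh,W)=\sum_{q\mid W}\varphi(q)q^{-n}.\]
Its average over $\bx$ is $\bE\sigma_W^2$, which proves the lemma for these families.

For $\cF_4$, let $S(q,b)=\sum_{x\bmod q}e(bx^3/q)$. Detecting the congruence with additive characters, and averaging over $k$ and then over $a$, gives the stated formula with
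\[\gamma(q)=q^{-5}\sum_{\substack{b\bmod q\\(b,q)=1}}|S(q,b)|^4.\]
Finally, $S(q,b)\ll q^{2/3}$ for $(b,q)=1$ by \cite[Theorem 4.2]{Va}.
\end{proof}

It follows that $\fs(m!)$ tends to the finite limit $\fs=\sum_q\gamma(q)$.

\begin{proof}[Proof of Theorem \ref{local}]
We may assume $\eps<1$. Choose $z$ with $\sum_{q>z}\gamma(q)\le\eps/8$. Write $W=W'W''$, where $W'$ is composed of primes $p\le z$ and $W''$ of primes $p>z$. Then $\sigma_W=\sigma_{W'}\sigma_{W''}$. By Lemma \ref{moments} and Chebyshev's inequality,
\[\bP(\sigma_{W''}<1/2)\le\eps/2.\]
Taking $W=m!$ and letting $m\to\infty$, we find that $\prod_{p>z}\rho_p\ge1/2$. Each $\rho_p$ is positive, because Hensel's lemma provides a zero whenever $p\mid P(\0)$ and $p\nmid\partial_nP(\0)$. Thus $\rho>0$.

A polynomial in characteristic zero has finitely many critical values. As the constant term varies, $P$ almost surely has no singular zero in $\bZ_p^n$. If $P$ has a nonsingular zero there, then Hensel's lemma gives $\inf_j\sigma_{p^j}(P)>0$. So for small enough $c>0$, with probability at least $\prod_{p\le z}\rho_p-\eps/2$, we have $\sigma_{W'}\ge2c$ for all $W'$. The theorem follows.
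\end{proof}

\begin{lemma}
The polynomial $x_1^3+x_2^3+x_3^3+ax_3-k$ is inadmissible exactly when $a\equiv0$ and $k\equiv\pm4\pmod9$.
\end{lemma}
\begin{proof}
Let $p\ne3,7$. Then $x_1^3+x_2^3\equiv c\pmod p$ has a nonsingular solution for every $c$. This is clear if $p\mid c$ or $p\equiv2\pmod3$, and otherwise it follows from Hasse's bound, as $p+1-2\sqrt p>3$ for $p\ge13$. For $p=7$ only the classes $c\equiv\pm3$ are missed. We can avoid them, since $x_3^3+ax_3$ takes at least three values modulo $7$.

On $\bZ_3^2$, the values of $x_1^3+x_2^3$ are exactly the elements congruent to $0,\pm1,\pm2$ modulo $9$. If $3\nmid a$, then $x_3^3+ax_3$ attains $0$ and $\pm3$ modulo $9$. If $3\mid a$, its values modulo $9$ are $0$ and $\pm(1+a)$. Adding these sets of residues gives the result.
\end{proof}

\section{Lattices of Polynomials with Prescribed Zeros}\label{seclattice}
Here we prove Theorem \ref{variance} for $\cF_1$ and $\cF_2$ together. Put $F=0$ and $\ell=d$ in the first case, and $\ell=d-1$ in the second. In both cases $\ell\ge2$ and $n\ge\ell+1$.

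Let $\nu(\bx)\in\bR^D$ be the vector of all monomials of degree at most $\ell$. Let $\nu_0(\bx)$ be the same vector with the entries of degree less than $\ell$ replaced by $0$. Define
\[P_\ba(\bx)=F(\bx)+\ba\cdot\nu(\bx),\qquad\Phi_\bb(\bu)=F(\bu)+\bb\cdot\nu_0(\bu).\]
For bounded $\bu$ we then have
\begin{equation}\label{scale}
T^{-\ell-1}P_{T\bb}(T\bu)=F(\bu)+\bb\cdot T^{-\ell}\nu(T\bu),\qquad T^{-\ell}\nu(T\bu)=\nu_0(\bu)+O(1/T).
\end{equation}
Our family is $\{P_\ba:\ba\in\bZ^D\cap T\cB\}$, where $\cB$ is a semialgebraic subset of the unit ball with positive volume.

\begin{lemma}\label{weight1}
For almost every $\bb_0\in\cB$ there are an open ball $\cU$ about $\bb_0$ and a function $w\in C_c^\infty(\bR^n\setminus\{\0\})$, with $0\le w\le\eta$, such that the following holds. For $\bb\in\cU$, the polynomial $\Phi_\bb$ has no singular zero on the support of $w$, and the smooth function $J(\bb)=\int w\,\delta(\Phi_\bb)$ takes values in $[1/2,2]$.
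\end{lemma}
\begin{proof}
Since $\nu_0(\bu)\ne\0$ for $\bu\ne\0$, the parametric form of Sard's theorem shows that $\Phi_{\bb_0}$ has no singular zero in $\bR^n\setminus\{\0\}$ for almost every $\bb_0$. The leading form of $\Phi_{\bb_0}$ is indefinite, of degree at most $n$. Choose a thin closed cylinder avoiding $\0$ such that this form is positive on one end and negative on the other.

If the cylinder is dilated by a large factor $R$, then $\Phi_{\bb_0}$ vanishes on each segment that joins the ends and is parallel to the axis. So the zero set has area $\gg R^{n-1}$ in a region where $\|\bu\|\asymp R$ and $\|\nabla\Phi_{\bb_0}\|\ll R^{n-1}$. Summing over a sparse sequence of $R$, we see that $\delta(\Phi_{\bb_0})$ has infinite mass.

We may therefore choose $\chi\in C_c^\infty(\bR^n\setminus\{\0\})$ with $0\le\chi\le1$ and $Z=\int\chi\,\delta(\Phi_{\bb_0})\ge1/\eta$. Take $w=\chi/Z$, and take $\cU$ small.
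\end{proof}

Let $\cX$ be the set of $\bx\in\bZ^n$ at which $n$ linearly independent elements of $\cP_{n,1}$ of norm at most $T^{2/5}$ vanish.

\begin{lemma}\label{good}
All but $o(T^n)$ of the $\bx\in\bZ^n$ with $\|\bx\|\ll T$ lie in $\cX$.
\end{lemma}
\begin{proof}
The elements of $\cP_{n,1}$ vanishing at $\bx$ form a lattice of rank $n$ and determinant $\|(1,\bx)\|\ll T$. Put $Y=T^{1/n}/\log T$. If the first minimum is at most $Y$, then $|\bc\cdot\bx|\le Y$ for some $\bc\in\bZ^n$ with $0<\|\bc\|\le Y$. The number of such $\bx$ is
\[\ll T^{n-1}\sum_{0<\|\bc\|\le Y}Y/\|\bc\|\ll T^{n-1}Y^n=o(T^n).\]
For the other $\bx$, Minkowski's second theorem bounds the last minimum by $O(T/Y^{n-1})$. This is at most $T^{2/5}$, as $n\ge3$.
\end{proof}

The bounds for successive minima in the next lemma are proved as in \cite[Lemma 2.1]{BZ}.

\begin{lemma}\label{pairs}
Let $\bx,\by\in\cX$ be distinct, and put $\bh=\by-\bx=g\bh_0$. The sets
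\[\{\ba\in\bZ^D:P_\ba(\bx)=0\},\qquad\{\ba\in\bZ^D:P_\ba(\bx)=P_\ba(\by)=0\}\]
are cosets of lattices of ranks $D-1$ and $D-2$. Their determinants are $\|\nu(\bx)\|$ and $\|\nu(\bx)\wedge\nu(\by)\|/g$, and all their successive minima are $O(T^{4/5})$. Moreover,
\begin{equation}\label{wedge}
\|\nu(\bx)\wedge\nu(\by)\|\gg(\|\bx\|\|\by\|)^{\ell-1}(\|\bx\wedge\bh\|+\|\bh\|).
\end{equation}
\end{lemma}
\begin{proof}
Evaluation at $\bx$ maps $\cP_{n,\ell}$ onto $\bZ$. Evaluation at both points maps it onto the group $\{(u,v)\in\bZ^2:u\equiv v\bmod g\}$, which has index $g$ and contains $(F(\bx),F(\by))$. So both sets are non-empty. The determinant of each kernel is the Jacobian of the evaluation map divided by the index of its image, as claimed.

Let $L$ and $L'$ run over the short linear polynomials that vanish at $\bx$ and $\by$ respectively. The products of the $L$ with monomials of degree at most $\ell-1$ span the first kernel over $\bR$. We claim that the products of the $LL'$ with monomials of degree at most $\ell-2$ span the second. To check this, homogenise, and choose real coordinates $X_0,\dots,X_n$ in which $(1,\bx)$ and $(1,\by)$ are the first two basis vectors. The forms vanishing at both points are spanned by the monomials other than $X_0^\ell$ and $X_1^\ell$. Each of these is divisible by some $X_iX_j$ with $i\ne0$ and $j\ne1$. This proves the claim, and hence the bound for the minima.

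After its coordinates are multiplied by suitable positive constants, $\nu$ satisfies $\nu(\bx)\cdot\nu(\by)=(1+\bx\cdot\by)^\ell$. So if $\vartheta$ is the angle between $(1,\bx)$ and $(1,\by)$, the angle between the rescaled vectors has squared sine $1-\cos^{2\ell}\vartheta\ge\sin^2\vartheta$. This gives \eqref{wedge}, because $\|(1,\bx)\wedge(1,\by)\|^2=\|\bx\wedge\bh\|^2+\|\bh\|^2$.
\end{proof}

Suppose that a lattice $\Lambda\subset\bR^D$ has rank $j$ and successive minima $O(T^{4/5})$. Then it has a fundamental domain of diameter $O(T^{4/5})$. So if $T\Pi$ is the affine span of a coset $\ba_0+\Lambda$, and $\omega\in C_c^\infty(\bR^D)$, we have
\begin{equation}\label{count}
\sum_{\ba\in\ba_0+\Lambda}\omega(\ba/T)=\frac{T^j}{\det\Lambda}\left(\int_\Pi\omega+O(T^{-1/5})\right).
\end{equation}
With $\cU$, $w$ and $J$ as in Lemma \ref{weight1}, define
\[N(\ba)=T^{\ell+1-n}\sum_{\substack{\bx\in\cX\\P_\ba(\bx)=0}}w(\bx/T).\]

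\begin{lemma}\label{twomoments}
Let $W$ be fixed and let $\omega\in C_c^\infty(\cU)$ be non-negative. Then
\begin{align}
\lim_{T\to\infty}T^{-D}\sum_{\ba\in\bZ^D}\omega(\ba/T)\sigma_W(P_\ba)N(\ba)&=\fs(W)\int\omega J,\label{first}\\
\limsup_{T\to\infty}T^{-D}\sum_{\ba\in\bZ^D}\omega(\ba/T)N(\ba)^2&\le\fs\int\omega J^2+\eta\int\omega J.\label{second}
\end{align}
\end{lemma}
\begin{proof}
Fix $\bx\in\cX$. The coset $\{\ba:P_\ba(\bx)=0\}$ splits into $W^{D-1}$ classes modulo $W$. As the constant term varies, these are all the classes with $P_\ba(\bx)\equiv0\pmod W$. By \eqref{palm}, the mean of $\sigma_W$ over them is $\fs(W)$. We apply \eqref{count} to each class and use \eqref{scale}. The expression in \eqref{first} becomes
\[\fs(W)\,T^{-n}\sum_{\bx\in\cX}w(\bx/T)\left(\int\omega(\bb)\,\delta(\Phi_\bb(\bx/T))\dd\bb+o(1)\right).\]
By Lemma \ref{good} we may drop the condition $\bx\in\cX$. What remains is a Riemann sum, and changing the order of integration in its limit gives \eqref{first}.

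The diagonal terms of $N(\ba)^2$ sum to at most $\eta N(\ba)$. By \eqref{first} with $W=1$, they account for the last term of \eqref{second}. By Lemma \ref{pairs} and \eqref{count}, the other terms contribute
\begin{equation}\label{off1}
T^{-2n}\sum_{\substack{\bx,\by\in\cX\\\bx\ne\by}}w(\bx/T)w(\by/T)\frac{gT^{2\ell}}{\|\nu(\bx)\wedge\nu(\by)\|}\left(\int_{\Pi_{\bx,\by}}\omega+O(T^{-1/5})\right),
\end{equation}
where $\Pi_{\bx,\by}=\{\bb:P_{T\bb}(\bx)=P_{T\bb}(\by)=0\}$. Let $t$ be the distance from $\bx$ to the line $\bR\bh_0$. By \eqref{wedge}, each summand is
\[\ll\frac{T^2}{\|\bh_0\|(1+t)}.\]
Given $\bh_0$ and $R\ge1$, there are $O(TR^{n-1})$ choices of $\bx$ with $t\le R$. Since $n\ge3$, dyadic summation shows that the pairs with a given $g$, with $t\le R_1$ and with $\|\bh\|\le R_2$ contribute
\[\ll g^{1-n}(R_1/T)^{n-2}(R_2/T)^{n-1}\]
to \eqref{off1}, for any $R_1,R_2\ge1$.

Fix a large $Z$. If $\|\bx\wedge\by\|<T^2/Z^2$, then $t<T/Z$ or $\|\bh\|<T/Z$. So these pairs, together with those having $g>Z$, contribute $O(1/Z)$. For the remaining pairs, \eqref{scale} shows that the summand is $g\Psi(\bx/T,\by/T)+o(1)$ uniformly, where
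\[\Psi(\bu,\bv)=w(\bu)w(\bv)\lim_{s\to0^+}\frac1{4s^2}\int_{|\Phi_\bb(\bu)|,|\Phi_\bb(\bv)|\le s}\omega(\bb)\dd\bb.\]
This function is continuous where $\bu\wedge\bv\ne\0$. Write $g=\sum_{q\mid\bh,\,q\le Z}\varphi(q)$, drop the conditions $g\le Z$ and $\bx,\by\in\cX$, and pass to Riemann sums. The upper limit of \eqref{off1} is then at most $\fs\iint\Psi+O(1/Z)$. Fatou's lemma gives $\iint\Psi\le\int\omega J^2$, and letting $Z\to\infty$ proves \eqref{second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variance} for $\cF_1$ and $\cF_2$]
Cover all but a proportion $\eta$ of $\cB$ by finitely many disjoint small cubes, each having its closure in one of the balls $\cU$ of Lemma \ref{weight1}. When $\ba/T$ lies in such a cube $Q$, put $N_T(P_\ba)=N(\ba)$ and $J_T(P_\ba)=J(\ba/T)$, using the weight $w$ attached to that ball. Elsewhere put $N_T=J_T=0$. Only the variance bound needs checking.

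Choose a non-negative $\omega\in C_c^\infty(\cU)$ with $\omega\ge1$ on $Q$ and $\int\omega\le2\operatorname{vol}Q$. Expand the square, and apply \eqref{second}, and \eqref{first} with $\omega J$ in place of $\omega$. This gives
\begin{align*}
\limsup_{T\to\infty}T^{-D}\sum_{\ba/T\in Q}(N_T-\sigma_WJ_T)^2&\le(\fs-\fs(W))\int\omega J^2+\eta\int\omega J\\
&\le8(\fs-\fs(W)+\eta)\operatorname{vol}Q.
\end{align*}
Now sum over $Q$, take $W=m!$, and let $m\to\infty$.
\end{proof}

\section{Bounds on Integer Points near Quadrics}\label{secquadric}
This section proves Theorem \ref{variance} for $\cF_3$. Replacing $f$ by $-f$ if necessary, it is enough to treat $k>0$. Put $A=T^\theta$ and $X=T^2/A$, and fix $\eps\in(0,1/2)$ with $\theta\ge1/2+\eps$. Let $H$ be the Hessian determinant of $F$, and put $\Delta=\min\{|F|,|H|\}$.

\subsection{The choice of weights.}
\begin{lemma}\label{hessian}
The form $H$ is non-zero, and $\int_{\bS^2}(\Delta+\kappa)^{-1}\ll\log^2(2/\kappa)$ for $0<\kappa\le1$.
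\end{lemma}
\begin{proof}
Over $\bC$ we can transform $F$ into $c_1x^3+c_2y^3+c_3z^3+6\mu xyz$. Here $c_1=c_2=c_3=1$ in the smooth case, while $c_3=0$ and $\mu\ne0$ in the three nodal cases. The Hessian is then a non-zero multiple of
\[(c_1c_2c_3+2\mu^3)xyz-\mu^2(c_1x^3+c_2y^3+c_3z^3).\]
In the smooth case this lies in the Hesse pencil, so it is smooth or a triangle. In the nodal cases it has the same type as $F$. Thus $H\ne0$, and the curve $H=0$ has at worst nodes.

Near any of its zeros on $\bS^2$, each of $F$ and $H$ therefore has the form $s$ or $\pm s^2\pm t^2$ in suitable local coordinates, by the implicit function theorem and the Morse lemma. The bound follows by integration.
\end{proof}

\begin{lemma}\label{weight2}
There is a $w\in C_c^\infty(\bR^3)$, supported where $F>0$, with $0\le w\le\eta$ and the following properties. The function $J(t)=\int w\,\delta(F-t)$ lies in $C_c^\infty((0,2))$, is at most $1$, and equals $1$ on $[\eta,1]$. Moreover,
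\begin{equation}\label{bilip}
\|\nabla F(\bu)-\nabla F(\bv)\|\gg\|\bu-\bv\|\qquad(\bu,\bv\in\operatorname{supp}w).
\end{equation}
\end{lemma}
\begin{proof}
The curve $F=0$ has infinitely many real points and finitely many singular points. So it has a nonsingular real point, and $1/F$ is not integrable on $\bS^2\cap\{F>0\}$.

On the set $\{F>0,\ H\ne0\}$, each fibre of $\nabla F$ has at most eight points, by B\'ezout's theorem. Ordering each fibre lexicographically divides this set into eight semialgebraic cones, on each of which $\nabla F$ is injective. A semialgebraic set differs from its interior by a null set. Hence the interior $U$ of one of these cones satisfies $\int_{U\cap\bS^2}1/F=\infty$.

Choose $\chi\in C_c^\infty(U\cap\bS^2)$ with $0\le\chi\le1$ and $Z=\int_{\bS^2}\chi/(3F)\ge1/\eta$. Take any non-negative function $J$ of the kind described, and put
\[w(\bu)=Z^{-1}\chi(\hat\bu)J(F(\bu)).\]
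In polar coordinates one finds that $\int w\,\delta(F-t)=J(t)$. Finally, $\nabla F$ is an injective local diffeomorphism on $U$, so \eqref{bilip} holds on compact subsets of $U$.
\end{proof}

Note that $\int w^2\le\eta\int J\le2\eta$. We also fix a radial Schwartz function $\omega\ge0$ on $\bR^3$, with $\int\omega=1$, which is positive on the closed unit ball and has Fourier transform supported in that ball. A multiple of the squared Fourier transform of a narrow bump function will do. Put
\[K(t)=\int_{\bR^2}\omega(t,u,v)\dd u\dd v.\]
Then $K$ is an even non-negative Schwartz function, $\int K=1$, and $\widehat K$ is supported in $[-1,1]$.

\subsection{A uniform count for quadrics.}
The next estimate is of the type proved by Hlawka \cite{Hl} for convex bodies. We need to know how it depends on the quadric.

\begin{lemma}\label{quadric}
Let $q(\bu)=\bu^t\sM\bu+c$, where $c\ne0$ and $\sM$ is a real symmetric $3\times3$ matrix with entries $O(1)$ and $|\det\sM|\gg T^{-1/2}$. Let $v$ lie in a bounded subset of $C_c^\infty(\bR^3)$, and let $\bz_0\in\bR^3$. Then
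\[T^{-3}\sum_{\bz\in\bz_0+\bZ^3}v(\bz/T)XK(Xq(\bz/T))=\int vXK(Xq)+O\left(\frac{X^2}{T^3|c\det\sM|^{1/2}}+\frac1T\right).\]
\end{lemma}
\begin{proof}
We have $XK(Xq)=\int\widehat K(t/X)e(tq)\dd t$. We may also write
\[v(\bu)=e^{-\pi\|\bu\|^2}\int V(\bze)e(\bze\cdot\bu)\dd\bze,\]
where $V$ decays rapidly, uniformly in $v$. Let $\lambda_1,\lambda_2,\lambda_3$ be the eigenvalues of $\sM$, so that $T^{-1/2}\ll|\lambda_j|\ll1$. By Poisson summation and the evaluation of a Gaussian integral, the error is at most
\begin{equation}\label{poisson}
\sum_{\bm\in\bZ^3\setminus\{\0\}}\int|V(\bze)|\,|G(T\bm-\bze)|\dd\bze,
\end{equation}
where, in coordinates given by an orthonormal eigenbasis,
\[G(\bxi)=\int\widehat K(t/X)e(ct)\prod_{j=1}^3(1-2it\lambda_j)^{-1/2}\exp\left(-\frac{\pi\xi_j^2}{1-2it\lambda_j}\right)\dd t.\]

The integrand is $O(\exp(-c_1\|\bxi\|^2/(1+t^2)))$ for some $c_1>0$. Hence $\sum_\bm|G(T\bm-\bze)|\ll X(1+X/T)^3\ll T^5$ for every $\bze$, and the range $\|\bze\|>T/2$ contributes $O(1/T)$ to \eqref{poisson}. In the complementary range, $\bxi=T\bm-\bze$ satisfies $\|\bxi\|\ge T\|\bm\|/2$. So the values $|t|\le T^{3/4}$ also contribute $O(1/T)$.

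Now consider $\tau\le|t|\le2\tau$, where $T^{3/4}\le\tau\le X$. Here $s_j=2t\lambda_j$ satisfies $|s_j|\ge1$, and
\[\frac1{1-is_j}=\frac i{s_j}+r_j(t),\qquad r_j(t)=\frac{1-i/s_j}{1+s_j^2},\qquad|tr_j'(t)|\ll\operatorname{Re}r_j(t).\]
The integrand is therefore $B(t)e(ct-\beta/t)$, where $\beta=\sum_j\xi_j^2/(4\lambda_j)$ and
\[B(t)=\widehat K(t/X)\prod_j(1-is_j)^{-1/2}\exp(-\pi\xi_j^2r_j(t)).\]
Put $S=\sum_j\xi_j^2\operatorname{Re}r_j(t)$, so that $S\gg T^2\|\bm\|^2/\tau^2$. Then, for some $c_2>0$,
\[|B(t)|+\tau|B'(t)|\ll\frac{(1+S)e^{-\pi S}}{\tau^{3/2}|\det\sM|^{1/2}}\ll\frac{\exp(-c_2T^2\|\bm\|^2/\tau^2)}{\tau^{3/2}|\det\sM|^{1/2}}.\]

If $|\beta|\ge|c|\tau^2/2$, the phase $ct-\beta/t$ has second derivative $\gg|c|/\tau$ in absolute value. Otherwise its first derivative is monotone on each half of the range, and is at least $|c|/2$ in absolute value. By the first and second derivative tests \cite[Lemmas 4.2 and 4.4]{Ti}, the integral of $e(ct-\beta/t)$ over any subinterval is
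\[\ll(\tau/|c|)^{1/2}+\min\{\tau,1/|c|\}\ll(\tau/|c|)^{1/2}.\]
After an integration by parts, this range of $t$ contributes
\[\ll\frac1{\tau|c\det\sM|^{1/2}}\sum_{\bm\ne\0}\exp(-c_2T^2\|\bm\|^2/\tau^2)\ll\frac{\tau^2}{T^3|c\det\sM|^{1/2}}\]
to \eqref{poisson}. Summing over dyadic $\tau\le X$ completes the proof.
\end{proof}

For $\bh\in\bZ^3$ with $0<\|\bh\|\ll T$, define
\[v_\bh(\bu)=w\Bigl(\bu+\frac\bh{2T}\Bigr)w\Bigl(\bu-\frac\bh{2T}\Bigr),\qquad q_\bh(\bu)=\frac{f(T\bu+\bh/2)-f(T\bu-\bh/2)}{T^2\|\bh\|},\]
\[\cD(\bh)=T^{-3}\sum_{\bz\in\bh/2+\bZ^3}v_\bh(\bz/T)XK(Xq_\bh(\bz/T)),\qquad I(\bh)=\int v_\bh XK(Xq_\bh),\]
and
\[Y(\bh)=\min\left\{T^{1/2},\frac T{\|\bh\|\Delta(\hat\bh)}\right\}.\]
Observe that $Y(\bh)\gg1$.

\begin{lemma}\label{Dbound}
We have $I(\bh)\ll1$ and $\cD(\bh)\le I(\bh)+O(T^{-\eps}Y(\bh))$.
\end{lemma}
\begin{proof}
By Taylor's formula, $f(\bz+\bh/2)-f(\bz-\bh/2)=\bh\cdot\nabla f(\bz)+F(\bh)/4$. Thus
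\[q_\bh(\bu)=\bu^t\sM\bu+\mathbf l\cdot\bu+c_0,\qquad\|\mathbf l\|\ll\frac1T,\qquad c_0=\frac{F(\hat\bh)\|\bh\|^2/4+O(1)}{T^2},\]
where $2\sM$ is the Hessian matrix of $F$ at $\hat\bh$. By \eqref{bilip}, we have $\|\nabla q_\bh\|\gg1$ on the support of $v_\bh$.

Divide this support according to which partial derivative is large, and work along lines parallel to the corresponding axis. On each line $q_\bh$ has degree at most two, so the points in question lie in at most two intervals on which it is monotone with slope $\gg1$ in absolute value. This gives $I(\bh)\ll1$ and
\[\cD(\bh)\ll1+X/T\ll T^{1/2-\eps}.\]
The lemma follows when $\|\bh\|\Delta(\hat\bh)\le T^{1/2}$.

Suppose instead that $\|\bh\|\Delta(\hat\bh)>T^{1/2}$. Then $|\det\sM|=|H(\hat\bh)|/8\gg T^{-1/2}$. Completing the square translates $\bu$ by $O(T^{-1/2})$ and leaves a constant term $c$ with
\[c\det\sM=T^{-2}\bigl(F(\hat\bh)H(\hat\bh)\|\bh\|^2/32+O(1)\bigr).\]
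So $|c\det\sM|^{-1/2}\ll Y(\bh)$. Since $X^2/T^3=T/A^2\le T^{-\eps}$, Lemma \ref{quadric} gives the result.
\end{proof}

\subsection{Badly shaped lattices contribute little.}
For primitive $\bh_0\in\bZ^3$, let
\[n_A(\bh_0)=\#\{\bb\in\bZ^3:\bb\cdot\bh_0=0,\ 0<\|\bb\|\le\|\bh_0\|/A\}.\]

\begin{lemma}\label{bad}
We have
\[\sum_{0<\|\bh\|\ll T}\frac{Y(\bh)\,(T^{-\eps}+n_A(\bh_0))}{\|\bh_0\|}\ll T^{2-\eps}(\log T)^4.\]
\end{lemma}
\begin{proof}
If $\|\bh_0\|\le T^{1/2}$, then $n_A(\bh_0)=0$ and there are $O(T/\|\bh_0\|)$ choices of $g$. These terms contribute $\ll T^{3/2-\eps}\sum\|\bh_0\|^{-2}\ll T^{2-\eps}$.

Now let $R<\|\bh_0\|\le2R$, where $T^{1/2}\le R\ll T$, and put $\kappa=T^{-1/2}$. We have
\[\sum_{g\ll T/R}\frac{Y(g\bh_0)}{\|\bh_0\|}\ll\frac{T\log T}{R^2(\Delta(\hat\bh_0)+\kappa)}.\]
Cover $\bS^2$ by caps of radius $\kappa$ with bounded overlap. On each cap, $\Delta+\kappa$ is constant up to a bounded factor. As $\kappa R\ge1$, there are $O(\kappa^2R^3)$ vectors $\bh_0$ whose direction lies in a given cap.

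We next sum $n_A(\bh_0)$ over these vectors. Each $\bb$ that is counted is a multiple of a primitive vector $\bb_0$ with $B\le\|\bb_0\|<2B$, for some dyadic $B\le2R/A$. Each $\bb_0$ has $O(R/(AB))$ relevant multiples. It lies within $O(\kappa B)=O(1)$ of the plane orthogonal to the centre of the cap, so there are $O(B^2)$ choices for it.

Given $\bb_0$, the $\bh_0$ are primitive vectors of a plane lattice of determinant $\|\bb_0\|$, and they lie in a sector of area $O(\kappa R^2)$. Consecutive ones span non-overlapping triangles of area at least $B/2$. So their number is $O(1+\kappa R^2/B)=O(\kappa R^2/B)$. Multiplying these bounds and summing over $B$, we see that the sum of $n_A(\bh_0)$ over one cap is
\[\ll\kappa R^3A^{-1}\log T\le\kappa^2R^3T^{-\eps}\log T.\]
By Lemma \ref{hessian}, the present range of $\bh_0$ therefore contributes
\[\ll RT^{1-\eps}(\log T)^2\int_{\bS^2}(\Delta+\kappa)^{-1}\ll RT^{1-\eps}(\log T)^4.\]
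It remains to sum over dyadic $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variance} for $\cF_3$]
For $P=f+\ba\cdot\bx-k$, put
\begin{equation}\label{NJ}
N_T(P)=\sum_{P(\bx)=0}w(\bx/T),\qquad J_T(P)=J(k/T^3).
\end{equation}
Again only the variance bound needs checking. For a function $\Theta$ of $P$, write
\[\langle\Theta\rangle=(AT)^{-3}\sum_{\ba\in\bZ^3}\sum_{k\in\bZ}\omega(\ba/A)\Theta(P).\]
Fix $W$. By equidistribution modulo $W$, we have $\langle\sigma_W^2J_T^2\rangle\to\fs(W)\int J^2$.

In $\langle\sigma_WJ_TN_T\rangle$, the value of $k$ is determined by $\bx$ and $\ba$, and $k/T^3=F(\bx/T)+O(1/T+\|\ba\|/T^2)$. As $A=o(T^2)$, summing first over $\ba$ and using \eqref{palm} gives
\[\langle\sigma_WJ_TN_T\rangle\to\fs(W)\int w(\bu)J(F(\bu))\dd\bu=\fs(W)\int J^2.\]

The diagonal terms of $\langle N_T^2\rangle$ tend to $\int w^2\le2\eta$. In the other terms, write the two zeros as $\bz\pm\bh/2$. Then $\ba$ satisfies
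\[(\ba/A)\cdot\hat\bh=-Xq_\bh(\bz/T).\]
So $\ba$ is confined to a coset of the lattice $\Lambda=\bZ^3\cap\bh^\perp$, which has determinant $\|\bh_0\|$. The restriction of $\omega$ to the plane above is non-negative, has integral $K(Xq_\bh(\bz/T))$, and has Fourier transform supported in the unit disc. The dual of $\Lambda$ is obtained by rotating $\Lambda$ through a right angle and dividing by $\|\bh_0\|$. It therefore has $1+n_A(\bh_0)$ vectors of norm at most $1/A$. Poisson summation on the coset now gives
\[\sum_\ba\omega(\ba/A)\le\frac{A^2}{\|\bh_0\|}(1+n_A(\bh_0))K(Xq_\bh(\bz/T)).\]
By Lemmas \ref{Dbound} and \ref{bad}, the off-diagonal terms of $\langle N_T^2\rangle$ total at most
\begin{equation}\label{off2}
T^{-2}\sum_{\bh\ne\0}\frac{(1+n_A(\bh_0))\cD(\bh)}{\|\bh_0\|}\le T^{-2}\sum_{\bh\ne\0}\frac{gI(\bh)}{\|\bh\|}+o(1).
\end{equation}

For $\bs\ne\0$, define
\[j(\bs)=\int w(\bu+\bs/2)w(\bu-\bs/2)\,\delta\bigl(F(\bu+\bs/2)-F(\bu-\bs/2)\bigr)\dd\bu.\]
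This function has bounded support. By \eqref{bilip} it is continuous and is $O(1/\|\bs\|)$. Fatou's lemma gives $\int j\le\int J^2$.

With $\bs=\bh/T$, the coefficients of $q_\bh$ are within $O(1/T)$ of those of $(F(\bu+\bs/2)-F(\bu-\bs/2))/\|\bs\|$. Since $\|\nabla q_\bh\|\gg1$ on the support of $v_\bh$ and $X\to\infty$, it follows that $I(\bh)=\|\bs\|j(\bs)+o(1)$ uniformly in $\bh$. Now insert $g=\sum_{q\mid\bh}\varphi(q)$ into the right side of \eqref{off2}. The term indexed by $q$ is $O(\varphi(q)q^{-3})$ uniformly in $T$, and it tends to $\varphi(q)q^{-3}\int j$. So the right side of \eqref{off2} tends to $\fs\int j$.

Altogether,
\[\limsup_{T\to\infty}\langle(N_T-\sigma_WJ_T)^2\rangle\le2\eta+(\fs-\fs(W))\int J^2.\]
The function $\omega$ is bounded below on the unit ball, independently of $\eta$. The theorem follows on taking $W=m!$ and letting $m\to\infty$.
\end{proof}

\section{Bounding the variance for sums of three cubes}\label{seccubes}
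It remains to prove Theorem \ref{variance} for $\cF_4$. Let $F=x_1^3+x_2^3+x_3^3$ and $A=T^\theta$. In this section $\eps>0$ is arbitrarily small. By the symmetry $(\bx,k)\mapsto(-\bx,-k)$, we need only consider $k>0$.

We quote two classical estimates. By Hooley \cite{Ho}, the equation $x_1^3+x_2^3=y_1^3+y_2^3$ has $O(B^{5/3+\eps})$ solutions in positive integers up to $B$ with $\{x_1,x_2\}\ne\{y_1,y_2\}$. By \cite[Lemma 2.8, Theorems 4.1 and 4.2]{Va}, if $(b,q)=1$ and $|\beta|\le1/2$, then
\begin{equation}\label{weyl}
\sum_{1\le x\le B}e\bigl((b/q+\beta)x^3\bigr)\ll BQ^{-1/3}+Q^{1/2+\eps},\qquad Q=q(1+B^3|\beta|).
\end{equation}

The construction in Lemma \ref{weight2} applies to the cone $U=\{\bu:u_1<u_2<0<u_3,\ F(\bu)>0\}$. Using a fine partition of unity, we approximate the resulting weight uniformly by a finite sum $w$ of products $v_1(u_1)v_2(u_2)v_3(u_3)$. Each product is smooth, non-negative and compactly supported in $U$. With $J(t)=\int w\,\delta(F-t)$, we can ensure that $w\le\eta$, that $\int w^2\le3\eta$, and that $J\ge1/2$ on $[\eta,1]$. Define $N_T$ and $J_T$ by \eqref{NJ}, and put
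\[S_a(\alpha)=\sum_{\bx\in\bZ^3}w(\bx/T)e\bigl(\alpha(F(\bx)+ax_3)\bigr).\]

Let $W=m!$ and $Z\ge1$. Let $\mathfrak m$ be the set of $\alpha\in\bR/\bZ$ at distance more than $Z/T^3$ from every multiple of $1/W$. Fix an even Schwartz function $\omega\ge0$ on $\bR$ that is positive on $[-1,1]$, with $\int\omega=1$ and $\widehat\omega$ supported in $[-1,1]$.

\begin{lemma}\label{minor}
We have
\[\limsup_{T\to\infty}\frac1{AT^3}\sum_{a\in\bZ}\omega(a/A)\int_{\mathfrak m}|S_a(\alpha)|^2\dd\alpha\le\int w^2+O(m^{-1/3}+Z^{-1}),\]
with an implied constant that is independent of $m$ and $Z$.
\end{lemma}
\begin{proof}
By Poisson summation in $a$,
\[\frac1A\sum_a\omega(a/A)|S_a(\alpha)|^2=\sum_{\bx,\by}w(\bx/T)w(\by/T)e\bigl(\alpha(F(\bx)-F(\by))\bigr)\widehat\omega(A\|\alpha h\|),\]
where $h=x_3-y_3$. The terms with $h=0$ have a non-negative sum, so we may integrate them over the whole circle. As $u_1<u_2<0$ on the support of $w$, Hooley's theorem shows that they contribute $T^3\int w^2+o(T^3)$.

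The sum of the other terms is bounded by $O(1)$ expressions of the form
\[|E(\alpha)|^4\sum_{\substack{0<|h|\ll T\\\|\alpha h\|\le1/A}}|G_h(\alpha)|,\]
where
\[E(\alpha)=\sum_xv(x/T)e(\alpha x^3),\qquad G_h(\alpha)=\sum_zv_3\Bigl(\frac zT\Bigr)\tilde v_3\Bigl(\frac{z+h}T\Bigr)e\bigl(3\alpha h(z^2+hz)\bigr)\]
and $v,v_3,\tilde v_3\in C_c^\infty((0,\infty))$. In $G_h$ we may replace $\alpha h$ by its least residue $\lambda$ modulo $1$, which satisfies $|\lambda|\le1/A$.

Let $c>0$ be small. If $|\lambda|\ge c/T$, van der Corput's second derivative estimate \cite[Theorem 5.9]{Ti} gives $G_h\ll T|\lambda|^{1/2}+|\lambda|^{-1/2}\ll TA^{-1/2}$. If $|\lambda|<c/T$, the derivative $3\lambda(2z+h)$ of the phase has absolute value $\asymp|\lambda|T$, and less than $1/2$, on the support of the sum. Poisson summation and repeated integration by parts then give $G_h\ll T(1+T^2|\lambda|)^{-10}$. As $TA^{-1/2}\ge1$, we conclude in all cases that
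\begin{equation}\label{Gbound}
G_h(\alpha)\ll\frac T{A^{1/2}}+\frac{T\,\mathbf 1_{\|\alpha h\|\le T^{-19/10}}}{(1+T^2\|\alpha h\|)^2}.
\end{equation}

For the first term of \eqref{Gbound}, we use the majorant $\mathbf 1_{\|\lambda\|\le1/A}\ll A^{-2}|\sum_{0\le a\le A/4}e(a\lambda)|^2$ and integrate over the whole circle. The contribution is
\[\ll TA^{-3/2}\,\#\{x_1^3+x_2^3-x_3^3-x_4^3=ah:\ x_i\asymp T,\ 0<|h|\ll T,\ |a|\le A\}.\]
There are $O(T^3)$ solutions with $a=0$. When $a\ne0$, a choice of $x_1,x_2,x_3$ leaves $O(1+A/T)$ values of $x_4$, and then $O(T^\eps)$ values of $(a,h)$. So the contribution is $O(T^{4+\eps}A^{-3/2}+T^{3+\eps}A^{-1/2})$. This is $o(T^3)$, because $\theta>2/3$.

For the second term, suppose that $|\alpha h-j|$ and $|\alpha h'-j'|$ are at most $T^{-19/10}$, where $0<|h|,|h'|\ll T$. Then $|jh'-j'h|<1$. So all the fractions $j/h$ that occur for a given $\alpha$ equal a single reduced fraction $b/q$. Write $\alpha=b/q+\beta$ and $Q=q(1+T^3|\beta|)$. Then $q\mid h$ and $Q\ll T^{11/10}$.

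Summing over the multiples $h$ of $q$, we see that the second term of \eqref{Gbound} totals $O(T^2/Q)$. Also $E(\alpha)\ll TQ^{-1/3}$, by \eqref{weyl} and partial summation. For $\alpha\in\mathfrak m$ we have $q>m$ or $|\beta|>Z/T^3$. The contribution is therefore
\[\ll T^3\sum_{q\ge1}q^{-4/3}\int_{\bR}\frac{\mathbf 1_{q>m}+\mathbf 1_{|t|>Z}}{(1+|t|)^{7/3}}\dd t\ll T^3(m^{-1/3}+Z^{-1}).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{variance} for $\cF_4$]
For $|a|\le A$, let
\[S_a^*(\alpha)=\sum_{k\in\bZ}\sigma_W(F+ax_3-k)J(k/T^3)e(\alpha k).\]
By Parseval's identity, $\sum_k(N_T-\sigma_WJ_T)^2=\int_0^1|S_a-S_a^*|^2$.

Let $\alpha=b/W+t/T^3$ with $|t|\le Z$. Split both sums into residue classes modulo $W$, and note that $ax_3=o(T^3)$. We find that $S_a(\alpha)$ and $S_a^*(\alpha)$ are both equal to
\[\frac{T^3}{W^3}\sum_{\bx\bmod W}e\left(\frac{b(F(\bx)+ax_3)}W\right)\int J(u)e(tu)\dd u+o(T^3),\]
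uniformly in $a$ and $t$. So the complement of $\mathfrak m$ contributes $o(T^3)$ to the integral.

On $\mathfrak m$, partial summation in each class modulo $W$ gives $S_a^*(\alpha)\ll_W\|W\alpha\|^{-1}$. Hence $\int_{\mathfrak m}|S_a^*|^2\ll_WT^3/Z$. Together with Lemma \ref{minor}, this shows that
\[\limsup_{T\to\infty}\frac1{AT^3}\sum_{|a|\le A}\sum_k(N_T-\sigma_WJ_T)^2\le C_0\eta+O(m^{-1/3})+O_W(Z^{-1}),\]
where $C_0$ depends only on $\omega$. Let $Z\to\infty$ and then $m\to\infty$.
\end{proof}

Theorem \ref{variance} is now established for all four families, and with it Theorems \ref{main}, \ref{linear} and \ref{cubes}.

\end{document}
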